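\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\bT}{\mathbb T}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\diam}{diam}

\title{Scaling limit of the silhouette of directed animals\\ in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
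\maketitle

\begin{abstract}
We consider a uniform directed animal with $n$ sites on Dhar's three-dimensional lattice, or on a close variant, and project it along its preferred direction. We prove that the outline of this projection, rescaled by $n^{-5/12}$, converges in law to a nondegenerate random shape, and that the law of this shape is invariant under all rotations. Of Baxter's solution of the hard hexagon model, we use only the asymptotic number of animals. The proof rests on local identities between heaps of pieces, which express a change in the number of pieces as a dilation of the plane.
\end{abstract}

\section{Introduction}

A \emph{directed animal} on an oriented graph is a finite set of vertices, called \emph{sites}, each of which can be reached from a fixed source by an oriented path inside the set. In this paper the graph is $\mathbb Z^3$, with an edge from $p$ to $p+s$ for each of the seven nonzero vectors $s\in\{0,1\}^3$, and the source is the origin. This is the three-dimensional analogue of the directed triangular lattice. Removing the step $(1,1,1)$ gives the lattice studied by Dhar \cite{dhar}, which is treated in Section~\ref{examples}.

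In two dimensions, directed animals are encoded by one-dimensional walks \cite{gouyou}. This explains why their width has order $n^{1/2}$, and it also gives their local limit \cite{hms}. Viennot's heaps of pieces \cite{viennot} yield further exact results, such as Bacher's formul\ae{} for the average site perimeter \cite{bacher}.

In three dimensions no such encoding is known. Dhar observed that the animals can nevertheless be counted, using Baxter's solution of the hard hexagon gas \cite{baxter}: their number grows like $\mu^nn^{-5/6}$. Their shape has been studied by the methods of physics. The problem belongs to the universality class of the planar Yang--Lee edge \cite{cardy82,cardy85}, and a scaling relation \cite{family} predicts a width of order $n^{5/12}$. Sumedha and Dhar \cite{sumedha} relate the mean number of sites at a given transverse distance to a two-point function of the gas. We know of no earlier limit theorem for the random shape itself.

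\bigskip

Our aim is to prove such a theorem. The projection along $(1,1,1)$ maps $\mathbb Z^3$ onto the triangular lattice. The \emph{shadow} of an animal is the union of the closed hexagonal cells centred at the projections of its sites. Let $K_n$ be the shadow of a uniform animal with $n$ sites, translated so that the smallest disc containing it is centred at~$0$. The \emph{filling} of a compact set is its union with the bounded components of its complement.

\begin{theorem}\label{main}
The sequence $n^{-5/12}K_n$ is tight for the Hausdorff distance. There is a random compact connected set $\cK$ such that the filling of every subsequential limit has the law of $\cK$. Almost surely $\cK$ is not a point, and its law is invariant under all rotations about~$0$.
\end{theorem}

It follows that the exterior Riemann map, the convex hull and the diameter of $n^{-5/12}K_n$ converge in law along the whole sequence. The theorem concerns the outline only. We do not treat the holes of the shadow, the distribution of the sites inside it or the height of the animal, and we do not identify the law of~$\cK$.

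\bigskip

The starting point is in the spirit of \cite{bacher}: we compare heaps marked with various small patterns. One combination $T$ of patterns behaves as a conserved stress tensor, and this gives the invariance under rotations. Our main identity, \eqref{trace} below, has the form
\[
(1-11z^{-1}-z^{-2})\times\text{density}=\text{traces of conserved currents}+\det T+\text{constant},
\]
where $z$ is the activity of the gas. We sum it over a region surrounded by a wall. The first factor vanishes at the critical activity, so the left-hand side differentiates with respect to the size of the animal. The traces dilate the wall. The determinant also reduces to terms near the wall, and these are small. The resulting error is summable over dyadic scales, which is why we obtain a limit rather than subsequential limits.

Several ingredients have known origins. The observables $T$ and $T'$ of Section~\ref{identities} come from expanding Baxter's commuting face weights to second order, and their conservation laws are infinitesimal star-triangle relations. A similar stress tensor for loop models appears in \cite{cgs}. Lemma~\ref{parts} is a lattice form of Zamolodchikov's argument on the operator $T\bar T$ \cite{zamo}. For planar random-cluster models, rotation invariance was derived from the star-triangle relation in \cite{dkkmo}, and conformal limits are the subject of the recent preprint \cite{openai}. These works concern positive weights, whereas our gas has negative activity, and we do not use them.

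\bigskip

Section~2 collects what we need about heaps, and Section~3 relates them to animals. The local identities are proved in Section~4. Section~5 contains the estimates and the proof of Theorem~\ref{main}, and Section~6 gives three applications.

\section{Heaps of pieces}

\subsection{Basics}

Let $\omega=e^{i\pi/3}$ and $\bT=\mathbb Z+\mathbb Z\omega$. Two \emph{positions} of $\bT$ are \emph{concurrent} if they are equal or adjacent. We write $v(S)$ for the set of positions concurrent with some element of~$S$. A \emph{heap} is an element of the monoid generated by $\bT$ in which non-concurrent positions commute. Its letters, or \emph{pieces}, are partially ordered, and the positions of the minimal pieces form its \emph{base}. A \emph{pyramid} is a heap with exactly one minimal piece, its \emph{root}.

The letter $\gamma$ always denotes a pyramid, rooted anywhere. It has $|\gamma|$ pieces, of which $N_x(\gamma)$ are at position~$x$. Its weight is $t^\gamma=\prod_xt_x^{N_x(\gamma)}$, and other heaps are weighted in the same way. Let $\cH_{[S]}$ be the series of heaps with base included in~$S$, and let $\cP_x=\cH_{[x]}-1$ be the series of pyramids rooted at~$x$.

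For a finite set $\Lambda$, let $Z_\Lambda$ be the sum of $\prod_{x\in I}z_x$ over the independent sets $I\subseteq\Lambda$, where $z_x=-t_x$. For heaps confined to $\Lambda$, Viennot's formul\ae{} \cite{viennot} read
\begin{equation}\label{viennot}
\cH_{[S]}=\frac{Z_{\Lambda\setminus S}}{Z_\Lambda},\qquad
-\log Z_\Lambda=\sum_\gamma\frac{t^\gamma}{|\gamma|}.
\end{equation}
We let $\Lambda$ increase to $\bT$, coefficient by coefficient. Multiplying $t_x$ by $1+\delta$ multiplies $Z_\Lambda$ by $1-\delta\cP_x$. Hence
\begin{equation}\label{marked}
-\log(1-\delta\cP_x)=\sum_\gamma\bigl((1+\delta)^{N_x(\gamma)}-1\bigr)\frac{t^\gamma}{|\gamma|},
\qquad
\cP_x=\sum_\gamma N_x(\gamma)\frac{t^\gamma}{|\gamma|}.
\end{equation}
We write $\preceq$ for inequality of all coefficients.

\begin{lemma}\label{compare}
We have $\cH_{[S\cup S']}\preceq\cH_{[S]}\cH_{[S']}$. If $\gamma$ is rooted at $x$ and has a piece at every position of $S$, then $t^\gamma\cH_{[S]}\preceq\cP_x$.
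\end{lemma}

\begin{proof}
Given a heap with base in $S\cup S'$, push upwards its minimal pieces lying in $S'$. This factorizes it as $H_1H_2$, with bases in $S$ and $S'$. For the second claim, $H\mapsto\gamma H$ is an injection into the pyramids rooted at~$x$.
\end{proof}

\subsection{Runs and blocks}\label{blocks}

For $y\in S$, a heap with base in $S$ either has a minimal piece at $y$ or does not. Thus
\begin{equation}\label{recursion}
\cH_{[S]}=\cH_{[S\setminus\{y\}]}+t_y\cH_{[S\cup v(y)]}.
\end{equation}
Average this identity over $y\in S$, and iterate until the set has one element. Each sequence of choices is called a \emph{run}. Its weight is a positive number times one variable $t_y$ for each piece used. We obtain, for nonempty $S$,
\begin{equation}\label{renewal}
\cH_{[S]}=\sum_y\cB_S(y)\cH_{[y]},\qquad
\cH_{[x]}=1+\sum_y\cR_x(y)\cH_{[y]}.
\end{equation}
Here $\cB_S(y)$ counts the runs from $S$ to $\{y\}$, and $\cR_x(y)=t_x\cB_{v(x)}(y)$. The terms of $\cR_x(y)$ are called \emph{blocks}.

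A run with $m$ pieces stays within distance $m$ of its initial set. Moreover, if $|S|\ge2$, a block starting at $x$ may first grow a set containing $S+x$ and then shrink it to $S+x$. There are therefore a constant $c>0$ and a pyramid $\gamma$, depending only on $S$, such that
\begin{equation}\label{reach}
c\,t^{\gamma+x}\,\cB_{S+x}(y)\preceq\cR_x(y).
\end{equation}

\section{Directed animals and heaps of hexagons}

\subsection{The correspondence}

Give $(i,j,k)\in\mathbb Z^3$ the position $i+j\omega^2+k\omega^4$ and the height $i+j+k$. The heights available at one position form a class modulo~$3$. There is an edge from $p$ to $p'$ exactly when their positions are concurrent and $p'$ is higher than $p$ by $1$, $2$ or~$3$.

Reading the positions of an animal by increasing height gives a pyramid rooted at~$0$. Conversely, put the root of such a pyramid at height~$0$, and put every other piece at the least available height above the concurrent pieces that precede it. These maps are inverse to each other. This is the usual correspondence \cite{viennot}; see also \cite{dhar,dfg}.

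\subsection{Animals according to size}

Let $a_n$ be the number of pyramids with $n$ pieces rooted at~$0$. By \eqref{viennot}, the series $-\sum_{n\geq1} a_n(-z)^n$ is the density of hard hexagons at activity~$z$. This function is algebraic. Its unique singularity of least modulus is $-t_c$, where
\[t_c=\frac{5\sqrt5-11}2,\qquad t_c^2+11t_c-1=0,\]
and it diverges there with exponent $1/6$. We use this known result in the following form.

\begin{theorem}[Baxter \cite{baxter}, Dhar \cite{dhar}, Joyce \cite{joyce}]\label{count}
There is a constant $\alpha>0$ such that $a_nt_c^n\sim\alpha n^{-5/6}$.
\end{theorem}

\begin{corollary}\label{tails}
Set every $t_x$ equal to $t_c$. The blocks starting at $x$ have total weight~$1$. The runs starting from a nonempty finite set $S$ have a total weight $c_S\in[1,\infty)$. In both cases, those with more than $m$ pieces have weight $O(m^{-1/6})$.
\end{corollary}

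\begin{proof}
With uniform weight $t$, the series of blocks satisfies
\begin{equation}\label{stable}
1-\cR(t)=1/\cH_{[0]}(t)\sim c\,(1-t/t_c)^{1/6}.
\end{equation}
Letting $t\to t_c$ gives the total weight, and taking $t=t_ce^{-1/m}$ gives the tail. The claims on runs follow from \eqref{reach} and from $\cH_{[S]}(t)\ge\cH_{[0]}(t)$.
\end{proof}

\section{Local identities}\label{identities}

\subsection{Notations and results}

Attach a symbol $\sigma_x$ to each position. Attach a symbol $M_e$ and an extra activity $z_e$ to each edge of~$\bT$. An \emph{observable} is a polynomial in these commuting symbols, with coefficients in $\mathbb R[z,1/z]$. We write $X(x)$ for the translate of $X$ by~$x$.

The mean of a monomial is defined by
\[
\Bigl\langle\prod_{x\in I}\sigma_x\prod_{e\in E}M_e\Bigr\rangle
=\frac1{Z_\Lambda}\prod_{e\in E}z_e^{-1}\sum_J\prod_{x\in J}z_x.
\]
The sum is over the sets $J$ with $I\subseteq J\subseteq\Lambda$ whose set of induced edges is exactly~$E$. We use the conventions $\sigma_x^2=\sigma_x$ and $M_e^2=0$. By \eqref{viennot}, this mean is either zero or a Laurent monomial in the activities times $\cH_{[v(I')]}$, where $I'$ consists of $I$ and the ends of the edges of~$E$.

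\begin{definition}
An observable is \emph{null} if its mean vanishes as soon as all activities in some fixed finite region equal $z$, whatever the other activities are. We write $X\approx Y$ if $X-Y$ is a sum of null observables and of differences $gX'-X'$, where $g$ is an isometry of~$\bT$. We write $X\simeq Y$ if only horizontal translations $g$ are needed.
\end{definition}

Let $\zeta=1+1/z$. An edge $e=ac$ is the short diagonal of a rhombus $abcd$. Set
\[
T_e=M_e+\sigma_b\sigma_d-\sigma_a-\sigma_c,\qquad T'_e=\zeta\sigma_b\sigma_d-M_e.
\]
For $i$ modulo $6$, we write $T_i$, $T_i'$ and $M_i$ when $e$ joins $0$ to $\omega^i$. Define
\begin{align*}
D&=\textstyle\sum_i\omega^iT_i,\qquad F=T_3+T_4-T_0-T_1,\qquad F^*=T_5+T_0-T_2-T_3,\\
Q&=2T_4'+T_4\cdot(T_3-T_0-T_1)+F\cdot T_4(1),\\
Y&=2T_0T_1+T_0T_2+F\cdot T_2(1).
\end{align*}
With $a\times b=\operatorname{Im}(\bar ab)$, we have $D\times\omega=\frac{\sqrt3}2F^*$ and $D\times\omega^2=-\frac{\sqrt3}2F$.

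\begin{theorem}\label{local}
Let $X$ be $1$, $M_e$ or $T_e$, where $x$ is not a vertex of the rhombus of~$e$. Let $e_i$ be the edge from $x$ to $x+\omega^i$. For arbitrary activities,
\begin{equation}\label{ward}
\av{D(x)X}=\av{f(x)X},\qquad\text{where}\quad f(x)=\sum_i\omega^i\Bigl(1-\frac{z_{e_i}}{z_x}\Bigr)M_i(x).
\end{equation}
In particular $F(x)X$ is null. Moreover,
\begin{gather}
T_4(\omega)\simeq T_4,\qquad Q(\omega)\simeq Q,\label{conserved}\\
(1-11z^{-1}-z^{-2})\,\sigma_0+z^{-1}-1\approx Y-2Q+5\zeta T_4.\label{trace}
\end{gather}
\end{theorem}

\subsection{Identities on one hexagon}

Write $s_i=\sigma_{\omega^i}$. The occupied neighbours of $0$ form an independent subset of a $6$-cycle. Up to rotation, it is $\emptyset$, $\{0\}$, $\{0,2\}$, $\{0,3\}$ or $\{0,2,4\}$. Let $\one_A$ be the indicator that this subset is~$A$, which is a polynomial in the~$s_i$.

\begin{proof}[Proof of \eqref{ward}]
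Take $x=0$. The factor $X$ does not involve the centre, and does not allow two adjacent neighbours of $0$ to be occupied. Removing the particle at $0$ therefore gives $\av{M_iX}=(z_0/z_{e_i})\av{\one_{\{i\}}X}$. It remains to check that
\[\sum_i\omega^i\bigl(\one_{\{i\}}+s_{i-1}s_{i+1}-s_i\bigr)=0.\]
On the four nonempty subsets above, this sum is $1-1$, $\omega-1-\omega^2$, $-1-\omega^3$ and $-\sum_i(-\omega)^i$ respectively. All four vanish.
\end{proof}

For constant activity, removing the central particle shows in the same way that, up to null observables, $\sigma_0=\one_\emptyset/\zeta$, $M_i=\one_{\{i\}}$ and $M_iM_j=\one_{\{i,j\}}/z$ for $i\ne j$. Expanding the products and discarding forbidden configurations gives, again up to null observables,
\begin{equation}\label{products}
\begin{aligned}
T_0T_2&=z^{-1}\one_{\{0,2\}}-M_0-M_2+\sigma_0+s_0s_2+s_1s_3s_5,\\
T_0T_3&=z^{-1}\one_{\{0,3\}}-M_0-M_3+\sigma_0+s_0s_3-s_1s_3s_5-s_0s_2s_4.
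\end{aligned}
\end{equation}

\begin{lemma}\label{second}
We have $T_4'-T_1'-T_4T_0+T_1T_3\simeq0$.
\end{lemma}

\begin{proof}
By rotated forms of \eqref{products}, the left-hand side reduces to
\[\zeta\bigl(s_3s_5+\one_{\{1,3\}}\bigr)-M_3-\zeta\bigl(s_0s_2+\one_{\{0,4\}}\bigr)+M_0.\]
Now $s_3s_5+\one_{\{1,3\}}=s_3-\one_{\{3\}}-s_0s_3$, and similarly for the other bracket. What remains is $\zeta(s_3-s_0)-(\zeta+1)(M_3-M_0)$, a sum of horizontal differences.
\end{proof}

\begin{lemma}\label{discriminant}
We have
\[3T_0T_2+2T_0T_3-4T_0'+5\zeta T_0\approx(1-11z^{-1}-z^{-2})\sigma_0+z^{-1}-1.\]
\end{lemma}

\begin{proof}
Let $p_1,p_2,p_3,p_4$ be the indicators of $\{0\}$, $\{0,2\}$, $\{0,3\}$ and $\{0,2,4\}$. Since $\sigma_0\approx s_0$, we have
\begin{align*}
\sigma_0&\approx p_1+2p_2+p_3+p_4,&1&\approx\zeta\sigma_0+6p_1+6p_2+3p_3+2p_4,\\
T_0&\approx p_1+p_2+p_4-2\sigma_0,&T_0T_2&\approx\sigma_0-2p_1+\zeta p_2+2p_4,\\
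T_0'&\approx\zeta(p_2+p_4)-p_1,&T_0T_3&\approx\sigma_0-2p_1+\zeta p_3-2p_4.
\end{align*}
The left-hand side of the lemma is thus equivalent to
\[(5-10\zeta)\sigma_0-6p_1+2p_4+\zeta(5p_1+4p_2+2p_3+p_4)\approx(5-8\zeta)\sigma_0+(\zeta-2)(3p_1-p_4).\]
The first line of the table gives $3p_1-p_4\approx1-(\zeta+3)\sigma_0$. We obtain $(11-9\zeta-\zeta^2)\sigma_0+\zeta-2$, as claimed.
\end{proof}

\subsection{The second current and the trace identity}

\begin{proof}[Proof of \eqref{conserved}]
We have $T_4-T_4(\omega)=T_4-T_1\simeq F$, which is null. For $Q$, we go through its image under the half-turn,
\[Q^*=2T_1'+T_1\cdot(T_0-T_3-T_4)-F\cdot T_1(-1).\]
By translation, $F\cdot F(1)\simeq F\cdot F(-1)$. Discarding the terms that are null by \eqref{ward} at~$0$, this becomes
\[F\cdot\bigl(T_4(1)+T_0\bigr)\simeq-F\cdot\bigl(T_1(-1)+T_3\bigr).\]
Using this and $T_0^2\simeq T_3^2$, we find $Q-Q^*\simeq2(T_4'-T_1'-T_4T_0+T_1T_3)$. Hence $Q\simeq Q^*$ by Lemma~\ref{second}.

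Next, the definitions give
\[Q(\omega)-Q^*=F(\omega)\cdot\bigl(T_1+T_1(1)\bigr)+F\cdot\bigl(T_1+T_1(-1)\bigr).\]
By translation, $F\cdot\bigl(F(\omega)+F(\omega-1)\bigr)\simeq F(\omega)\cdot\bigl(F+F(1)\bigr)$. By \eqref{ward} at $0$, the left-hand side reduces to $F\cdot(T_1+T_1(-1))$. By \eqref{ward} at $\omega$, the right-hand side reduces to $-F(\omega)\cdot(T_1+T_1(1))$. Hence $Q(\omega)\simeq Q^*$.
\end{proof}

\begin{proof}[Proof of \eqref{trace}]
The edge of $T_4(1)$ joins $\omega^5$ to $1$. Reflect in its perpendicular bisector, then rotate by $\pi/3$:
\[2F\cdot T_4(1)\approx(T_2+T_3-T_5-T_0)\cdot T_4(1)\approx F\cdot T_2(1).\]
It follows that $Y-2Q\approx3T_0T_2+2T_0T_3-4T_0'$, and Lemma~\ref{discriminant} applies.
\end{proof}

\subsection{A summation by parts}

The last identity of this section shows that $Y$ behaves like a Jacobian determinant. Let
\[G=F^*\sum_{k\ge0}T_1(k)-F\sum_{k\ge1}T_2(k),\]
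and let $G^*$ be its image under the half-turn.

\begin{lemma}\label{parts}
Replace the products $T_eT_{e'}$ by the entries of any symmetric and absolutely summable array. Then
\[\sum_x(G+G^*)(x)=\sum_x\bigl(T_0T_1+T_2T_3+T_3T_4+T_5T_0+T_5T_1+T_2T_4\bigr)(x).\]
\end{lemma}

\begin{proof}
Since $T_3(x)=T_0(x-1)$, the terms of $\sum_x G(x)$ that contain a horizontal edge telescope to $\sum_x(T_0T_1+T_2T_3)(x)$. With $x$ and $y$ in a common row, ordered from left to right, the other terms are
\[\sum_{x\le y}T_5(x)T_1(y)-\sum_{x<y}T_4(x)T_2(y)-\sum_{x\le y}T_2(x)T_1(y)+\sum_{x<y}T_1(x)T_2(y).\]
The half-turn adds $3$ to the indices and reverses the order. The first two sums and their images leave $\sum_x(T_5T_1+T_2T_4)(x)$. The last two cancel with their images, because $T_4(x+\omega)=T_1(x)$ and $T_5(x+\omega)=T_2(x+1)$.
\end{proof}

\section{Asymptotic results}

\subsection{Pyramids in a large domain}

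Fix a smooth Jordan domain $\Omega$ and a function $\psi\in C_c^\infty(0,\infty)$. Define
\[\Phi_\Omega(N,L)=\sum_{\gamma\subset L\Omega}\psi\Bigl(\frac{|\gamma|}N\Bigr)\frac{t_c^{|\gamma|}}{|\gamma|},\qquad \cE=L^2N^{-5/6},\]
where $\gamma\subset L\Omega$ means that all positions of $\gamma$ lie in $L\Omega$. Theorem~\ref{count} gives $\Phi_\Omega=O(\cE)$.

\begin{proposition}\label{flow}
There is $\eta>0$ such that, uniformly for $N^{1/3}\le L\le N^2$, for $1\le r\le2$ and for all rotations $\rho$,
\[\Phi_{\rho\Omega}(rN,r^{5/12}L)=\Phi_\Omega(N,L)+O(\cE N^{-\eta}).\]
\end{proposition}

In the proof, the sign $\lesssim$ hides constants and powers of $\log N$. A quantity is \emph{small} if it is $O(\cE N^{-\eta})$ for an absolute constant $\eta>0$. It is \emph{negligible} if it decays faster than every power of~$N$. All estimates remain valid when the range of $L$ is enlarged by bounded factors.

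Choose $r_0>0$ and a smooth function $d$ on the plane with the following properties. Within distance $r_0$ of $\partial\Omega$, it is the signed distance to $\partial\Omega$, negative inside. Elsewhere $|d|>r_0$, and $d(x)=|x|$ for large~$|x|$.

\begin{lemma}\label{kneser}
For $0<r<r_0/2$ and every nonempty compact set $K$, the set of $x$ such that $|\max_{K+x}d|\le r$ has area $O(r)$, uniformly in~$K$.
\end{lemma}

\begin{proof}
The set $\{x:\max_{K+x}d<r_0\}$ has uniformly bounded diameter. The points in question lie at a distance between $r_0-r$ and $r_0+r$ from its boundary. Let $A(s)$ be the area of the $s$-neighbourhood of that boundary. Kneser's inequality \cite{kneser}, valid for any compact planar set, states that $A(b)-A(a)\le q^2\bigl(A(b/q)-A(a/q)\bigr)$ for $0<a<b$ and $q\ge1$. Apply it to an interval of length $O(r)$ around $r_0$, and sum over about $1/r$ values $q\in[1,2]$ for which the intervals $[a/q,b/q]$ are disjoint.
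\end{proof}

\subsection{A soft wall}

Take $w\asymp N^{1/100}$, $\kappa\asymp w^{-1/2}$ and $\lambda=\log^2N$. Set
\[u(x)=\frac Lw\,d\Bigl(\frac xL\Bigr),\qquad W=\frac\kappa{1+e^{-u}},\qquad h=W\min\bigl(1,e^{(\lambda-u)/2}\bigr).\]
The functions $u$ and $\log h$ are $O(1/w)$-Lipschitz, and
\begin{equation}\label{smooth}
(1+|x|/L)\bigl(w|\nabla W|+w^2|\nabla^2W|\bigr)\lesssim h,\qquad\sum_xh(x)\lesssim\kappa wL.
\end{equation}
From now on $t_x=-z_x=te^{-W(x)}$, and $z_e$ is given by the same formula at the midpoint of~$e$. In $\av{X(x)}$, the variable $z$ of the coefficients is set to~$z_x$. All means become Laurent series in~$t$. We write $\av X_\infty$ for the mean when $W$ is replaced by the constant~$\kappa$.

For a series $g=\sum g_nt^n$, let
\[\cL g=\sum_n\psi(n/N)g_nt_c^n,\qquad\|g\|=\sum_{N/C\le n\le CN}|g_n|t_c^n,\qquad\|g\|_0=\sum_{n\le CN}|g_n|t_c^n.\]
Our estimates hold for every fixed $C$, and we enlarge $C$ finitely many times without mention. With this convention,
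\begin{equation}\label{norms}
\|gg'\|\lesssim\|g\|\,\|g'\|_0+\|g\|_0\|g'\|,\qquad\|\cP_x\|_0\lesssim N^{1/6}.
\end{equation}

Write $W(\gamma)=\sum_xN_x(\gamma)W(x)$. The soft version of $\Phi_\Omega$ is
\[\Phi=\sum_\gamma\psi\Bigl(\frac{|\gamma|}N\Bigr)\frac{t_c^{|\gamma|}}{|\gamma|}\bigl(e^{-W(\gamma)}-e^{-\kappa|\gamma|}\bigr).\]
We differentiate it with $\kappa$ and $w/L$ held fixed. By \eqref{marked},
\begin{equation}\label{dilation}
L\partial_L\Phi=\cL\sum_x\bigl(x\cdot\nabla W(x)\bigr)\cP_x.
\end{equation}
All errors will be measured against the series $\cW=\sum_xh(x)\cP_x$.

\begin{lemma}\label{wall}
We have $\|\cW\|\lesssim\cE w/L$ and $\|\cW\|_0\lesssim w^{2/3}L$. The difference $\Phi-\Phi_\Omega$ is small.
\end{lemma}

\begin{proof}
By \eqref{marked}, $\cW=\sum_\gamma h(\gamma)e^{-W(\gamma)}t^{|\gamma|}/|\gamma|$, where $h(\gamma)=\sum_xN_x(\gamma)h(x)$. Fix a pyramid with $n$ pieces, $w\le n\le CN$, and sort its translates by the maximum of $u$ over their positions.

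There are $O(L^2)$ translates with maximum below $-\lambda$. They lie in $L\Omega$, and their $W(\gamma)$ is negligible.

By Lemma~\ref{kneser}, the number of translates with maximum in $[-\lambda,\lambda]$ is $\lesssim wL$. Each of them has $h(\gamma)e^{-W(\gamma)}\le1$.

If the maximum exceeds $\lambda$, connectedness provides at least $w$ pieces within distance $w$ of the point where it is attained. Then $e^{-W(\gamma)}\le e^{-\kappa w/2}$, which is negligible. Summed over all translates, $h(\gamma)$ and $\kappa n-W(\gamma)$ are bounded by a power of~$N$. These translates thus contribute negligibly to both $\cW$ and~$\Phi$.

Summing over pyramids with $a_nt_c^n/n\lesssim n^{-11/6}$ proves the first and last claims. It also bounds the part of $\|\cW\|_0$ with $n\ge w$ by $w^{1/6}L$, up to logarithms. The part with $n<w$ is $\lesssim w^{1/6}\sum_xh(x)\lesssim w^{2/3}L$.
\end{proof}

Near the wall, every source may be replaced on average by a multiple of a single source.

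\begin{lemma}\label{ratio}
Suppose that $|k|\lesssim h$, and that $|k(x)-k(y)|\lesssim h(y)|x-y|/w$ whenever $|x-y|\le w$. For a fixed nonempty finite set $S$,
\[\Bigl|\cL\sum_xk(x)\bigl(\cH_{[S+x]}-c_S\cP_x\bigr)\Bigr|\lesssim w^{-1/24}\|\cW\|.\]
\end{lemma}

\begin{proof}
Expand $\cH_{[S+x]}$ by \eqref{renewal}, and call a run short if it has at most $m=w^{1/4}$ pieces. For a short run ending at $y$, we make three replacements. We replace $k(x)$ by $k(y)$, we replace the weights $te^{-W}$ of its pieces by $t$, and we ignore its size in the argument of~$\psi$. By Corollary~\ref{tails}, the short runs contribute $c_S\cL\sum_yk(y)\cP_y$, with an error
\[\lesssim\bigl(m/w+\kappa m+m/N+m^{-1/6}\bigr)\|\cW\|\lesssim w^{-1/24}\|\cW\|.\]

Let $\cL_+$ be defined like $\cL$, with a nonnegative test function equal to $1$ near the support of~$\psi$. By \eqref{reach} and positivity, the contribution of the long runs is
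\[\lesssim\cL_+\sum_{x,y}h(x)\cR_x^{\mathrm{long}}(y)\cH_{[y]}
=\cL_+\sum_xh(x)\Bigl(\cP_x-\sum_y\cR_x^{\mathrm{short}}(y)\cH_{[y]}\Bigr).\]
Apply the first part of the proof to the short blocks, with $k=h$. Since blocks have total weight~$1$, the main terms cancel and only the error remains.
\end{proof}

\subsection{The linear terms}

For an observable $X$, let $\bar X$ be its average under the twelve symmetries of $\bT$ that fix~$0$. Set
\[\{X\}=\sum_x\bigl(\av{\bar X(x)}-\av{\bar X}_\infty\bigr).\]
Each coefficient of this sum converges absolutely, since $W$ tends to $\kappa$ exponentially fast.

\begin{lemma}\label{virial}
If $X\approx0$, then $\cL\{X\}$ is small. If $X(\omega)\simeq X$, then $\|\{X\}\|\lesssim\cE$, and $\cL\{X\}-b_XL\partial_L\Phi$ is small for a constant $b_X$ that depends only on~$X$.
\end{lemma}

\begin{proof}
Call \emph{gradient term} a finite sum of expressions
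\[\bigl(a\cdot\nabla W(x)+\varepsilon(x)\bigr)\,t^j\,\cH_{[S+x]},\qquad(1+|x|/L)\,|\varepsilon(x)|\lesssim\kappa h(x)/w,\]
where the vector $a$, the integer $j$ and the set $S$ are fixed.

We claim that $\av{X(x)}$ is a gradient term when $X$ is null. Resetting the activities on a finite set $B$ to $z_x$ turns $Z_{\Lambda\setminus S}$ into
\[\sum_{I\subseteq B\setminus S\text{ independent}}\ \prod_{y\in I}(z_x-z_y)\,Z_{\Lambda\setminus(S\cup v(I))}.\]
Insert this in the identity which says that $X$ is null, and divide by $Z_\Lambda$. We find that $\av{X(x)}$ is a sum of terms, each containing a difference of two nearby activities. Taylor's formula and \eqref{smooth} prove the claim. Changing the position at which the coefficient $z$ is evaluated also produces only gradient terms.

If $X\approx0$, the differences of translates telescope, so $\{X\}$ is a sum over $x$ of gradient terms. By Lemmas \ref{compare} and~\ref{wall}, its norm is $\lesssim\|\cW\|/w\lesssim\cE/L$.

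Now suppose that $X(\omega)\simeq X$, and let $\ell(x)=2\operatorname{Im}(x)/\sqrt3$ be the row number of~$x$. Then
\[\sum_x\bigl(\av{X(x)}-\av X_\infty\bigr)=\sum_x\ell(x)\bigl(\av{X(x)}-\av{X(x+\omega)}\bigr).\]
Horizontal differences telescope in each row. What is left is the sum of $\ell(x)$ times a gradient term, which has norm $\lesssim(L/w)\|\cW\|\lesssim\cE$. The errors $\varepsilon(x)$, and the replacement of $t^j$ by $t_c^j$, have a small effect under~$\cL$. Terms with $S$ empty are annihilated by~$\cL$. To the others we apply Lemma~\ref{ratio}, with $k=(w/L)\,\ell\;a\cdot\nabla W$. Up to a small error, we obtain $\cL\sum_x(Ax\cdot\nabla W(x))\cP_x$, where the matrix $A$ depends only on~$X$. Averaging over the twelve symmetries makes $A$ scalar, and \eqref{dilation} concludes.
\end{proof}

\subsection{The quadratic term}

Let $\theta=\av{T_0}_\infty=\sum_{m\geq1}\theta_me^{-\kappa m}t^m$, and let $\widetilde T_e=T_e-\theta$.

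\begin{lemma}\label{stress}
We have $\theta_mt_c^m=O(m^{-11/6})$.
\end{lemma}

\begin{proof}
Let $T(z)$ and $M(z)$ be the means of $T_e$ and $M_e$ at constant activity~$z$. Apply \eqref{ward} with $X=1$ and activities $ze^{-p\cdot x}$, where $p$ is a small vector. The half-turn about the midpoint of $e$ shows that $\av{T_e}=T(z_e)+O(|p|^2)$, coefficient by coefficient. The terms of first order in $p$ therefore give $zT'(z)=-M(z)$. We conclude with Lemma~\ref{compare} and Theorem~\ref{count}.
\end{proof}

\begin{lemma}\label{outside}
Let $e$ be an edge. The sum of $\|\av{M_e\widetilde T_{e'}}\|_0$, over the edges $e'$ at distance at least $2w$ from $e$ and with $u(e')\ge\lambda-1$, is negligible, uniformly in~$e$.
\end{lemma}

\begin{proof}
We have $\av{M_eT_{e'}}=\av{M_e}\av{T_{e'}}'$, where the prime means that the positions concurrent with an end of $e$ are removed. Compare the heaps contributing to $\av{T_{e'}}'$ with those contributing to~$\theta$.

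Heaps with fewer than $w$ pieces are the same in both, and their weights agree up to a factor $1+O(we^{-u(e')})$. Larger heaps have at least $w-O(1)$ pieces within distance $w+O(1)$ of $e'$, so they carry a negligible factor. This handles the edges within distance $N^3$ of $e$ or of the origin, whose number is polynomial. For the other edges, all heaps with at most $CN$ pieces are the same in both series, and their weights agree up to a factor $1+O(Ne^{-u(e')/2})$. These errors have a negligible sum.
\end{proof}

\begin{lemma}\label{quadratic}
There is an absolute constant $b$ such that $\cL\{Y\}-bL\partial_L\Phi$ is small.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{parts} to each coefficient of the array $\av{\widetilde T_e\widetilde T_{e'}}-\av{\widetilde T_e\widetilde T_{e'}}_\infty$, and average over the symmetries. The term $F^*\widetilde T_1$ of $G$ disappears, as it is odd under the reflection in $\mathbb R\omega$. Moving the term $-F\cdot\widetilde T_2(1)$ to the other side, we get
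\begin{equation}\label{split}
\{Y\}=6\theta\{T_4\}+\tfrac2{\sqrt3}\{D\times V\},\qquad V=\sum_{k\ge1}\omega\widetilde T_1(k)+\sum_{k\ge2}\omega^2\widetilde T_2(k).
\end{equation}
In $\cL(\theta\{T_4\})$, the terms of $\theta$ of degree at least $\sqrt N$ are negligible because of the factor $e^{-\kappa m}$. By Lemmas \ref{virial} and~\ref{stress}, we may then replace $\theta$ by the number $\sum_m\theta_mt_c^m$, with an error $\lesssim\kappa^{5/6}\cE$. So the first term of \eqref{split} has the required form. We show that the second has small norm.

By \eqref{ward}, $\av{D(x)\times V(x)}=\av{f(x)\times V(x)}$, and the mean at constant activity is zero. The coefficients of $f(x)$ are $O(\kappa e^{-|u(x)|}/w)$. Lemma~\ref{outside} bounds $\|\av{M_i(x)V(x)}\|_0$ by a power of $N$, so the positions with $|u(x)|>\lambda/2$ contribute negligibly. It suffices to bound
\begin{equation}\label{goal}
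\sum_{|u(x)|\le\lambda/2}\frac{h(x)}w\,\bigl\|\av{M_i(x)V(x)}\bigr\|,
\end{equation}
the symmetric images being treated in the same way.

Consider the vector-valued flow that carries $(c-a)\widetilde T_{ac}$ from $a$ to~$c$. Its divergence is $D$, and $V(x)$ is its flux across a ray of the dual lattice starting near~$x$. This ray may cross the interior of $L\Omega$, where we have no good estimate. We replace it by a dual path that follows the outward normal up to the Jordan curve $\{u=\lambda\}$, then this curve up to its last intersection with the ray, and then the ray. The flux changes by $\sum_ym_x(y)D(y)$, where the $m_x(y)$ are winding numbers. They are bounded in terms of $\Omega$, since the closed path follows a curve of bounded total curvature. Four kinds of terms result.

\emph{Terms $D(y)$ with $|y-x|\le2$.} Their products with $M_i(x)$ are local observables. By Lemma~\ref{compare}, they contribute $\lesssim\|\cW\|/w\lesssim\cE/L$ to \eqref{goal}.

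\emph{The other terms $D(y)$.} By \eqref{ward}, we may replace $D(y)$ by $f(y)$. By Lemma~\ref{compare}, the mean $\av{M_i(x)M_j(y)}$ is dominated by a multiple of $\cP_x\cP_y$, up to a bounded power of~$t$. By \eqref{norms} and Lemma~\ref{wall}, the contribution is
\[\lesssim w^{-2}\|\cW^2\|\lesssim w^{-2}\|\cW\|\,\|\cW\|_0\lesssim w^{-1/3}\cE.\]

\emph{Edges along the normal.} If $y$ is an end of such an edge, then $|x-y|\lesssim w$. Also $h(x)\lesssim h(y)$, because the normal points outwards. Each $x$ is paired with $\lesssim w^2$ positions $y$, and conversely. Since $\sum_xh(x)\|\cP_x\|=\|\cW\|$, the contribution is
\[\lesssim\frac1w\sum_{x,y}\Bigl(h(x)\|\cP_x\|\,\|\cP_y\|_0+h(y)\|\cP_y\|\,\|\cP_x\|_0\Bigr)\lesssim wN^{1/6}\|\cW\|\lesssim\frac{w^2N^{1/6}}L\,\cE.\]
This is small because $L\gtrsim N^{1/3}$. The part $-\theta$ of $\widetilde T$ obeys the same bound, as $\|\theta\|_0\lesssim1$ and $\|\theta\|$ is negligible.

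\emph{The remaining edges.} They contribute negligibly, by Lemma~\ref{outside}.
\end{proof}

\subsection{Dilations and rotations}

\begin{proof}[Proof of Proposition~\ref{flow}]
Apply $X\mapsto\cL\{X\}$ to \eqref{trace}. By \eqref{conserved} and Lemmas \ref{virial} and~\ref{quadratic}, the right-hand side gives an absolute constant times $L\partial_L\Phi$, up to a small error.

On the left, $\cL$ annihilates the terms $z^{-1}-1$, and $\av{\sigma_x}=-\cP_x$. A pyramid with $n$ pieces rooted at $x$ contributes $-t_c^ne^{-W(\gamma)}$ times
\begin{multline*}
\psi\Bigl(\frac nN\Bigr)+\frac{11e^{W(x)}}{t_c}\psi\Bigl(\frac{n-1}N\Bigr)-\frac{e^{2W(x)}}{t_c^2}\psi\Bigl(\frac{n-2}N\Bigr)\\
=\frac{1+t_c^{-2}}N\,\psi'\Bigl(\frac nN\Bigr)+O\bigl(N^{-2}+W(x)\bigr).
\end{multline*}
Here we used $t_c^2+11t_c=1$. As in Lemma~\ref{outside}, the roots with $u(x)>\lambda$ contribute negligibly once the value at constant activity is subtracted. For the $O(L^2)$ other roots, the subtracted value is negligible and $W(x)=h(x)$. The errors thus total $\lesssim\cE/N+\|\cW\|$, and the main term is $(1+t_c^{-2})N\partial_N\Phi$.

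Therefore $N\partial_N\Phi+\nu L\partial_L\Phi$ is small, for some absolute constant~$\nu$. Integrating and using Lemma~\ref{wall}, we see that $\Phi_\Omega(rN,r^\nu L)-\Phi_\Omega(N,L)$ is small.

To identify $\nu$, take $\psi\ge0$ nonzero and $L\asymp N^2$. The pyramids counted then have diameter $o(L)$, and Theorem~\ref{count} gives $\Phi_\Omega\sim cL^2N^{-5/6}$ with $c>0$. This forces $r^{2\nu-5/6}=1$, that is, $\nu=5/12$.

For rotations, note that $\sum_xx\times\av{D(x)}=0$, because $\widetilde T_{ac}$ appears with the coefficient $a\times(c-a)+c\times(a-c)=0$. By \eqref{ward}, $\sum_xx\times\av{f(x)}=0$. To leading order, $f(x)$ equals $\frac12\sum_i\omega^i(\omega^i\cdot\nabla W)M_i(x)$. By symmetry, Lemma~\ref{ratio} replaces each $\av{M_i(x)}$ by the same nonzero multiple of~$\cP_x$. Moreover $\sum_i\omega^i(\omega^i\cdot\nabla W)=3\nabla W$. Hence $\cL\sum_x(x\times\nabla W(x))\cP_x$ is small. Up to sign, this is the derivative of $\Phi$ when $W$ is rotated. All our estimates are uniform over the rotations of $\Omega$, so we may integrate over the angle.
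\end{proof}

\subsection{Convergence of the silhouette}

Let $\nu=5/12$, and let $\Gamma_n$ be the set of positions of a uniform pyramid with $n$ pieces. For a compact set $K$, let $\varphi_\Omega(K)$ be the area of $\{x:K+x\subset\Omega\}$. By Lemma~\ref{kneser}, the function $\varphi_\Omega$ is Lipschitz for the Hausdorff distance. The same lemma shows that the number of lattice translates of $\Gamma_n$ inside $L\Omega$ is $\frac2{\sqrt3}L^2\varphi_\Omega(\Gamma_n/L)+O(L)$.

We first obtain convergence after averaging over the size. Put
\[m_\Omega(N,L)=\frac1N\sum_n\psi(n/N)\,\bE\,\varphi_\Omega(\Gamma_n/L).\]

\begin{lemma}\label{averaged}
The quantity $m_\Omega(N,N^\nu)$ converges as $N\to\infty$, and its limit is unchanged when $\Omega$ is rotated. For $\psi\ge0$,
\[\lim_{R\to\infty}\limsup_{N\to\infty}\frac1N\sum_n\psi(n/N)\,\bP\bigl(N^{-\nu}\diam\Gamma_n\notin[1/R,R]\bigr)=0.\]
\end{lemma}

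\begin{proof}
Use the test function $s^{11/6}\psi(s)$ in $\Phi_\Omega$. By Theorem~\ref{count}, $\Phi_\Omega/\cE=\frac{2\alpha}{\sqrt3}m_\Omega+o(1)$. The map $(N,L)\mapsto(rN,r^\nu L)$, with $r\geq1$, preserves both $\cE$ and the range $N^{1/3}\le L\le N^2$. We may therefore sum the errors of Proposition~\ref{flow} over dyadic scales. This gives
\begin{equation}\label{cauchy}
\sup_{r\ge1}\bigl|m_{\rho\Omega}(rN_0,r^\nu L_0)-m_\Omega(N_0,L_0)\bigr|\longrightarrow0\qquad(N_0\to\infty),
\end{equation}
uniformly for $N_0^{1/3}\le L_0\le N_0^2$. The choice $L_0=N_0^\nu$ proves the first claim.

Now let $\Omega$ be the unit disc. For $L_0=N_0^2$, the quantity $m_\Omega(N_0,L_0)$ tends to $\pi\int\psi$. We have $\varphi_\Omega\le\pi$, and $\varphi_\Omega$ vanishes on sets of diameter at least~$2$. So \eqref{cauchy} bounds the averaged probability that $\diam\Gamma_n\ge2N_0^{2-\nu}N^\nu$ by a quantity that tends to $0$ with $1/N_0$.

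For $L_0=N_0^{1/3}$, each pyramid counted by $\Phi_\Omega$ has at least $cN_0^{1/3}$ pieces at some position. Apply the first identity of \eqref{marked}, with uniform weight $t_ce^{-1/N_0}$ and $\delta=1/(2\cP_x)\asymp N_0^{-1/6}$. It shows that such pyramids have negligible total weight, so $m_\Omega(N_0,L_0)\to0$. We have $\varphi_\Omega\ge\pi/4$ on sets of diameter at most $1/2$. So \eqref{cauchy} similarly bounds the averaged probability that $\diam\Gamma_n\le\frac12N_0^{-1/12}N^\nu$.
\end{proof}

The blocks of Section~\ref{blocks} allow us to remove the average.

\begin{lemma}\label{deaverage}
Let $\varphi$ be a bounded, Lipschitz and translation invariant function of a compact set, and let $\delta>0$. There is a nonnegative $\psi\in C_c^\infty(0,\infty)$, depending only on $\delta$ and on the Lipschitz constant and supremum of $|\varphi|$, such that
\[\limsup_{n\to\infty}\Bigl|\bE\,\varphi(n^{-\nu}\Gamma_n)-\frac1n\sum_m\psi(m/n)\,\bE\,\varphi(n^{-\nu}\Gamma_m)\Bigr|\le\delta.\]
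\end{lemma}

\begin{proof}
At uniform weight $t_c$, blocks form a probability distribution. Take independent blocks, each one starting where the previous one ends. Let $S_j$ be the total size of the first $j$ blocks, and let $\Delta_j$ be the diameter of their set of positions. By \eqref{renewal}, the sequence $(S_j)$ hits $n$ with probability $u_n=a_nt_c^n$. Conditionally on this event, the positions used up to that time have the law of~$\Gamma_n$.

By \eqref{stable}, $S_j/j^6$ converges to a positive stable law of index $1/6$, with a continuous density~$p$. There are blocks of size~$1$, so Gnedenko's local limit theorem \cite[\S50]{gk} gives
\[\sum_k\bigl|\bP(S_j=k)-j^{-6}p(k/j^6)\bigr|\longrightarrow0.\]

Next, $\Delta_j/j^{6\nu}$ is tight. Indeed, counting the indices between $j$ and $2j$ gives, for any $A>1$,
\[j\,\bP\bigl(\Delta_j>Rj^{6\nu},\ S_j\ge j^6/A,\ S_{2j}\le Aj^6\bigr)\le\sum_{j^6/A\le m\le Aj^6}u_m\,\bP\bigl(\diam\Gamma_m>Rj^{6\nu}\bigr).\]
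In this range $u_m=O_A(j^{-5})$, and Lemma~\ref{averaged} applies with $N=j^6$.

Finally, take $j=\lfloor(\varepsilon n)^{1/6}\rfloor$ and condition on hitting~$n$. On the event $S_j=k<n$, this multiplies the law of the first $j$ blocks by $u_{n-k}/u_n$, and the remaining blocks form a translate of $\Gamma_{n-k}$. For $k\le\sqrt\varepsilon\,n$, the factor is $1+O(\sqrt\varepsilon)+o(1)$. Let $n\to\infty$ and then $\varepsilon\to0$. With probability tending to $1$, we have $S_j\le\sqrt\varepsilon\,n$ and $\Delta_j\le\varepsilon^{\nu/2}n^\nu$. Since $\Gamma_n$ is connected, deleting the first $j$ blocks moves it by at most $\Delta_j+1$ in Hausdorff distance. Hence $\bE\,\varphi(n^{-\nu}\Gamma_n)$ is approximated by
\[\sum_{k\le\sqrt\varepsilon\,n}\frac1{\varepsilon n}\,p\Bigl(\frac k{\varepsilon n}\Bigr)\bE\,\varphi(n^{-\nu}\Gamma_{n-k}).\]
It remains to fix a small $\varepsilon$ and to approximate this weight by a smooth one.
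\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Combine Lemmas \ref{averaged} and~\ref{deaverage} for Lipschitz cut-off functions of the diameter. This shows that $n^{-\nu}\diam\Gamma_n$ is tight in $[0,\infty)$, so $n^{-\nu}K_n$ is tight. The same lemmas with $\varphi=\varphi_\Omega$ show that $\bE\,\varphi_\Omega(n^{-\nu}K_n)$ converges, and that the limit is unchanged when $\Omega$ is rotated.

Let $K$ be the filling of a subsequential limit, which is connected. Let $\Theta$ be the image of (law of $K$)$\,\otimes\,$(Lebesgue measure) under $(K,x)\mapsto K+x$. Filling does not change $\varphi_\Omega$. So the finite number $\Theta(\{K':K'\subset\Omega\})$ does not depend on the subsequence.

The same holds for every bounded open set $O$ with connected complement. Indeed, a connected subset of $O$ lies in a single component, and each component is an increasing union of smooth Jordan domains. The events $\{K'\subset O\}$ are stable under intersection, and countably many of them separate the filled connected compact sets. They therefore generate the Borel $\sigma$-field of these sets and determine~$\Theta$. Since $K$ is centred, $\Theta$ determines its law, which we call the law of~$\cK$. The same uniqueness argument gives the invariance under rotations.

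In particular, $n^{-\nu}\diam\Gamma_n$ converges in law to $\diam\cK$. The second part of Lemma~\ref{averaged} then shows that $\bP(\diam\cK=0)=0$.
\end{proof}

\section{Examples}\label{examples}

\subsection{Width, convex hull and exterior map}

Let $g_n$ be the conformal map from $\{|\xi|>1\}$ onto the unbounded component of the complement of $K_n$, normalized by $g_n(\xi)\sim c\,\xi$ at infinity with $c>0$.

\begin{corollary}
After rescaling by $n^{-5/12}$, the map $g_n$ (for local uniform convergence) and the convex hull of $K_n$ (for the Hausdorff distance) converge in law to those of~$\cK$. The rescaled width of $K_n$ in a given direction has a limit law, which does not depend on the direction and has no atom at~$0$.
\end{corollary}

\begin{proof}
These objects depend only on the filling. They are continuous functions of a connected compact set that is not a point; for $g_n$, this is Carath\'eodory's kernel theorem. Such a set has zero width in at most one direction, so rotation invariance excludes an atom at~$0$.
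\end{proof}

\subsection{Animals on Dhar's lattice}

\begin{corollary}
Theorem~\ref{main} also holds without the step $(1,1,1)$, with limit $(1-t_c)^{-5/12}\cK$.
\end{corollary}

\begin{proof}
These animals correspond to \emph{strict} pyramids, in which no piece lies directly on another piece at the same position. Every pyramid arises from a unique strict one by replacing pieces with stacks, and this does not change the shadow. At weight $t_c$, a strict pyramid with $m$ pieces receives the total weight $\tau^m$, where $\tau=t_c/(1-t_c)$. The resulting size is a sum of $m$ independent geometric variables of mean $1/(1-t_c)$. The number of strict pyramids is asymptotic to a constant times $\tau^{-m}m^{-5/6}$ \cite{dhar}. The law of large numbers therefore transfers Lemma~\ref{averaged} to strict pyramids, with the stated change of scale.

For strict heaps, \eqref{recursion} holds with $(S\cup v(y))\setminus\{y\}$ in place of $S\cup v(y)$. This defines blocks for which Lemma~\ref{deaverage} and the proof of Theorem~\ref{main} apply unchanged.
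\end{proof}

\subsection{Hard hexagons near the Yang--Lee edge}

In terms of the gas, Theorem~\ref{main} gives finite-size scaling in every smooth simply connected container.

\begin{corollary}
Let $\Omega$ be a smooth Jordan domain, let $m>0$, and let $z=-t_c\exp(-mL^{-12/5})$. As $L\to\infty$,
\[L^{-12/5}\,z\,\partial_z\log Z_{L\Omega\cap\bT}\longrightarrow-\frac{2\alpha}{\sqrt3}\int_0^\infty s^{-5/6}e^{-ms}\,\bE\,\varphi_\Omega(s^{5/12}\cK)\,ds.\]
The limit does not depend on the orientation of $\Omega$ relative to the lattice.
\end{corollary}

\begin{proof}
By \eqref{viennot}, $z\,\partial_z\log Z_{L\Omega\cap\bT}=-\sum_{\gamma\subset L\Omega}|z|^{|\gamma|}$. Sort the pyramids by size, and apply Theorems \ref{main} and~\ref{count}. Dominated convergence applies, since each pyramid has $O(L^2)$ translates in~$L\Omega$.
\end{proof}

\end{document}
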